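\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\Ric{\operatorname{Ric}}
\def\vol{\operatorname{vol}}
\def\tr{\operatorname{tr}}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}
\def\l{\lambda}
\def\g{\gamma}
\def\p{\partial}
\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\Q{\mathcal{Q}}
\def\y{\mathbf{y}}
\numberwithin{equation}{section}

\begin{document}

\title[Buser's Inequality for Differential Forms]{Buser's Inequality for Differential Forms on Collapsed Manifolds with a Ricci Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the eigenvalues $\l_{k,p}$ of the Hodge Laplacian on exact $p$-forms of a closed $n$-manifold whose Ricci curvature is bounded from below, allowing arbitrary collapse. Firstly, we show that Buser's upper bound, which is false in each degree $2\le p\le n-1$, holds for the geometric mean over all degrees: if $\Ric\ge0$, then $\l_{k,1}\cdots\l_{k,n}\le C(n)(k/V)^2$, where $V$ is the volume. Secondly, we bound each $\l_{k,p}$ in terms of $k$, the volume and the diameter. For orientable manifolds with $\Ric\geq 0$ the bound is optimal in all three quantities up to a dimensional factor. We also prove that a complete manifold with $\Ric\ge0$ and a spectral gap on $p$-forms has volume growth of order at most $p-1$.
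\end{abstract}

\maketitle

\section{Introduction and Main Results}

The Hodge Laplacian links the analysis of a Riemannian manifold to its topology and to physics. Its kernel represents the cohomology, while its positive eigenvalues are the optimal constants in Poincar\'e inequalities for differential forms and include the squared frequencies of electromagnetic fields. It is therefore natural to ask which geometric quantities control these eigenvalues.

For functions, a lower bound on the Ricci curvature is enough. Let $M^n$ be closed, with volume $V$, diameter $D$ and $\Ric\ge-K$ for some $K\geq0$. Cheng \cite{Cheng} proved that the $k$-th positive eigenvalue satisfies $\l_k\le C(n)(K+k^2D^{-2})$. Buser \cite{Buser} and Li and Yau \cite{LY80} obtained the bound
\begin{equation}\label{Buser}
\l_k\le C(n)\left(K+(k/V)^{2/n}\right),
\end{equation}
which has the order of Weyl's law. Neither estimate requires a lower bound on the volume or on the injectivity radius.

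Much less is known for forms. Gentile and Pagliara \cite{GP} showed that for $2\le p\le n-2$ the first eigenvalue on $p$-forms can be arbitrarily large at unit volume. Upper bounds were proved by Dodziuk \cite{Dodziuk} under bounds on the sectional curvature and the injectivity radius, and by Lott \cite{Lott} under a lower bound on the sectional curvature, by means of Alexandrov geometry. With a Ricci lower bound, Colbois and Maerten \cite{CM} treated the rough Laplacian on $1$-forms. Recently Bhattacharya and Maity \cite{BM} proved a theorem of Cheng type in all degrees, assuming in addition a lower bound on the injectivity radius. On open manifolds, Charalambous and Lu \cite{CL} constructed approximate eigenforms with the help of Cheeger--Colding theory.

These works leave open what replaces \eqref{Buser} for $p$-forms when only the Ricci curvature is controlled and the manifold is allowed to collapse. The difficulty is that a cutoff function no longer suffices. A test form of degree $p$ needs $p$ almost parallel directions, and one has to know at which scale such directions exist. This paper answers the question, with constants that depend only on the dimension.

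Throughout, manifolds are connected, have no boundary and have dimension $n\ge2$. For closed $M$ and $1\le p\le n$, let
$$0<\l_{1,p}\le\l_{2,p}\le\cdots$$
be the eigenvalues of the Hodge Laplacian on exact $p$-forms. Thus $\l_{k,1}=\l_k$. The positive spectrum on all $p$-forms consists of the $\l_{k,p}$ and the $\l_{k,p+1}$. If $M$ is orientable, then $\l_{k,p}=\l_{k,n+1-p}$. With $B(x,r)$ denoting the closed ball, we put
$$R=\min\{D,K^{-1/2}\},\qquad N=\int_M\frac{dx}{\vol B(x,R)},\qquad v_0=\min_{x\in M}\vol B(x,R).$$
The number $N$ is at most the number of balls of radius $R/2$ needed to cover $M$. When $K=0$ we have $R=D$, $N=1$ and $v_0=V$.

Our first result extends Buser's inequality to forms.

\begin{theorem}\label{ThmA}
Let $M^n$ be closed with $\Ric\ge-K$, and set $\Lambda_{k,p}=\max_{j\le p}\l_{k,j}$. Then for every $k\ge1$,
\begin{equation}\label{eqA}
\prod_{p=1}^n\left(R^{-2}+\Lambda_{k,p}\right)\le C(n)\left(\frac{k+N}{V}\right)^2 .
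\end{equation}
In particular, if $\Ric\ge0$, then
\begin{equation}\label{eqA0}
\left(\l_{k,1}\l_{k,2}\cdots\l_{k,n}\right)^{1/n}\le\left(\Lambda_{k,1}\Lambda_{k,2}\cdots\Lambda_{k,n}\right)^{1/n}\le C(n)\,(k/V)^{2/n}.
\end{equation}
\end{theorem}

\begin{remark}
Since $\Lambda_{k,p}\ge\l_k$, inequality \eqref{eqA0} contains \eqref{Buser} for $K=0$. The geometric mean cannot be replaced by a single factor: for $2\le p\le n-1$, the quantity $\l_{1,p}V^{2/n}$ is unbounded even among manifolds of nonnegative sectional curvature (see Section \ref{secModels}).
\end{remark}

\begin{remark}
For $k=1$, the theorem bounds the volume by a product of $n$ spectral lengths. This may be compared with two earlier results. Perelman \cite{Perelman} showed that in nonnegative sectional curvature the volume is comparable to the product of the Urysohn widths. Savo \cite{Savo} showed that for a convex body the numbers $\l_{1,p}^{-1/2}$ are comparable to the axes of the John ellipsoid.
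\end{remark}

The second result concerns one degree at a time.

\begin{theorem}\label{ThmB}
Let $M^n$ be closed with $\Ric\ge-K$. Then for $1\le p\le n$ and $k\ge1$,
\begin{equation}\label{eqB}
\l_{k,p}\le C(n)\left[\left(\frac kV\right)^{2/n}+\left(\frac{R^{p-1}}{v_0}\right)^{2/(n-p+1)}\right].
\end{equation}
In particular, if $\Ric\ge0$, then
\begin{equation}\label{eqB0}
\l_{k,p}\le C(n)\left[\left(\frac kV\right)^{2/n}+\left(\frac{D^{p-1}}{V}\right)^{2/(n-p+1)}\right].
\end{equation}
If $M$ is orientable, $p$ may be replaced on the right-hand sides by $\min\{p,n+1-p\}$. For $p\le(n+1)/2$, inequality \eqref{eqB0} is optimal up to the value of $C(n)$, for every $k$ and at every degree of collapse.
\end{theorem}

\begin{remark}
Theorems \ref{ThmA} and \ref{ThmB} also hold if $\l_{k,p}$ is replaced by the $k$-th eigenvalue of the rough Laplacian $\nabla^*\nabla$ on $p$-forms (see Section \ref{secTest}). Thus we obtain upper bounds of the kind studied in \cite{CM} in all degrees.
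\end{remark}

The same test forms apply to complete manifolds.

\begin{theorem}\label{ThmC}
Let $M^n$ be complete with $\Ric\ge0$, and let $1\le p\le n$. Suppose that the spectrum of the Hodge Laplacian on $p$-forms lies in $[\l,\infty)$ for some $\l>0$. Then
$$\vol B(o,r)\le C(n)\,\l^{-(n-p+1)/2}\,r^{p-1}\qquad\text{for all }o\in M\text{ and }r>0.$$
For $p\le n/2$ both exponents are optimal.
\end{theorem}

\begin{remark}
The hypothesis holds if the curvature term in the Weitzenb\"ock formula on $p$-forms is at least $\l$. Theorem \ref{ThmC} is a spectral counterpart of Gromov's volume growth conjecture for positive scalar curvature, which was recently proved by Ge \cite{Ge}; see also \cite{Antonelli,Koirala,KZ}.
\end{remark}

Our proofs use the Fisher metric of the heat kernel. The idea of estimating volumes through this metric and the Nash entropy, and of showing that curvature obstructs it from having many large eigenvalues, comes from the works just cited. Its monotonicity and its relation to splitting were studied for Ricci flows by Chow and Koirala \cite{CK}. Here the obstruction is the spectrum itself. Where the Fisher metric has $p$ large eigenvalues, the heat kernel produces many exact $p$-forms of small energy. Where it does not, volume grows at most as in dimension $p-1$.

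Sections \ref{secHeat} and \ref{secFisher} contain the estimates for the heat kernel and its Fisher metric. In Section \ref{secTest} we derive a volume estimate and construct the test forms. The three theorems are proved in Sections \ref{secA}, \ref{secB} and \ref{secC}, and Section \ref{secModels} describes the model spaces which show their sharpness.

\section{Properties of the Heat Kernel}\label{secHeat}

In this section $M$ is either closed with $\Ric\ge-K$, or complete and noncompact with $K=0$ and $R=\infty$. All times lie in $(0,3R^2]$, so that $Kt\le3$. The letters $C$ and $c$ denote positive constants depending only on $n$.

Let $H(x,y,t)$ be the heat kernel of $\p_t-\Delta$ and let $P_t$ be the heat semigroup. We write $d=d(x,y)$ and $v(x,t)=\vol B(x,\sqrt t)$. The Bishop--Gromov theorem gives
\begin{equation}\label{V1}
v(x,t)\le Ct^{n/2},\qquad v(y,t)\le Ce^{Cd/\sqrt t}\,v(x,t),
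\end{equation}
and, for every $a>0$,
\begin{equation}\label{V2}
\int_Me^{-ad^2/t}\,dy\le C(n,a)\,v(x,t),\qquad \int_M\frac{e^{-ad^2/t}}{v(y,t)}\,dy\le C(n,a).
\end{equation}
We use the Gaussian bounds (see \cite{LY86} and \cite{JLZ}, and \cite{Davies} for the time derivative)
\begin{equation}\label{Gauss}
H\ge\frac{c\,e^{-d^2/(3t)}}{v(x,t)},\qquad H+t|\p_tH|\le\frac{C\,e^{-d^2/(5t)}}{v(x,t)}.
\end{equation}
We also use the Li--Yau inequality \cite{LY86}, with the gradient taken in either variable:
\begin{equation}\label{LY}
\frac{|\nabla H|^2}{H^2}\le2\,\frac{\p_tH}{H}+\frac Ct .
\end{equation}

For fixed $t$, put $\psi_y(x)=H(x,y,t)^{1/2}$. We have $|\nabla\psi_y|^2=|\nabla H|^2/(4H)$ and $\Delta\psi_y=(\frac12\p_tH-|\nabla\psi_y|^2)/\psi_y$. Hence \eqref{Gauss} and \eqref{LY} imply
\begin{equation}\label{psi}
\sqrt t\,|\nabla\psi_y(x)|+t\,|\Delta\psi_y(x)|\le C\,v(x,t)^{-1/2}e^{-d^2/(30t)}.
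\end{equation}

Set
$$\theta(t)=2\int_0^te^{-2Ks}\,ds.$$
This function is concave, $ct\le\theta\le2t$, $c\le\theta'\le2$, and $1/\theta\le1/(2t)+K$. The \emph{Fisher metric} and the \emph{Nash entropy} are
$$G(x,t)=\theta(t)\int_M\frac{d_xH\otimes d_xH}{H}\,dy,\qquad S(x,t)=-\int_MH\log H\,dy.$$
Let $\g_1(x,t)\ge\dots\ge\g_n(x,t)\ge0$ be the eigenvalues of $G$ with respect to the Riemannian metric. We abbreviate $S_t=S(\cdot,t)$ and $G_t=G(\cdot,t)$.

Since $(\p_t-\Delta_x)(-H\log H)=|\nabla_xH|^2/H$, we have
\begin{equation}\label{Seq}
(\p_t-\Delta)S=\frac{\tr G}{\theta}.
\end{equation}
By \eqref{Gauss}, $\log v(x,t)-C\le-\log H\le\log v(x,t)+C+d^2/(3t)$. Together with \eqref{V1} and \eqref{V2}, this yields
\begin{equation}\label{Svol}
|S(x,t)-\log v(x,t)|\le C,\qquad|P_tS_t(x)-\log v(x,t)|\le C.
\end{equation}

We write $\Var_{x,t}$ and $\Cov_{x,t}$ for the variance and covariance with respect to the probability measure $H(x,y,t)\,dy$. For $\xi\in T_xM$, the function
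$$F_\xi(y)=\sqrt{\theta(t)}\,\langle\nabla_x\log H(x,y,t),\xi\rangle$$
has mean zero, and
\begin{equation}\label{score}
\Var_{x,t}F_\xi=G(\xi,\xi),\qquad\Cov_{x,t}(F,F_\xi)=\sqrt{\theta(t)}\,\langle\nabla P_tF(x),\xi\rangle .
\end{equation}
The local Poincar\'e inequalities \cite[Theorem 4.7.2]{BGL} state that
\begin{equation}\label{Poinc}
\theta(t)\,|\nabla P_tF(x)|^2\le\Var_{x,t}F\le\theta(t)e^{2Kt}P_t(|\nabla F|^2)(x)
\end{equation}
for bounded Lipschitz functions $F$. By \eqref{score} and the first of these, $\Cov_{x,t}(F,F_\xi)^2\le|\xi|^2\Var_{x,t}F$. Letting $F$ approach $F_\xi$ gives
\begin{equation}\label{Gle1}
\g_1\le1.
\end{equation}

\section{Estimates for the Fisher Metric}\label{secFisher}

From here through Section \ref{secB}, $M$ is closed. We shall control the Fisher metric by the deficit in the second inequality of \eqref{Poinc}.

Fix $x$ and $T\le3R^2$. For smooth $F$ and $0\le s\le T$, put
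$$u_s=P_{T-s}F,\qquad e_F(s)=e^{2Ks}P_s(|\nabla u_s|^2)(x).$$
Differentiating and using Bochner's formula, we find
\begin{equation}\label{eprime}
\frac{d}{ds}P_s(u_s^2)(x)=\theta'(s)e_F(s),\qquad e_F'(s)\ge2P_s(|\nabla^2u_s|^2)(x).
\end{equation}
Thus $\Var_{x,T}F=\int_0^T\theta'e_F\,ds$, and
\begin{equation}\label{Qdef}
\Q(F):=\theta(T)e_F(T)-\Var_{x,T}F=\int_0^T\theta(s)e_F'(s)\,ds
\end{equation}
is a nonnegative quadratic form. Define
$$Q(x,T)=\sum_{i=1}^n\Q(F_{\xi_i}),$$
where $(\xi_i)$ is an orthonormal basis of $T_xM$ and the $F_{\xi_i}$ are taken at $(x,T)$. Note that $\Q(F_\xi)\le Q(x,T)|\xi|^2$.

\begin{prop}\label{propFisher}
The following hold for every $x\in M$.
\begin{enumerate}
\item Each $\g_p(x,t)$ is nonincreasing in $t$, and $\int_0^{3R^2}Q(x,t)\,\frac{dt}{t}\le C$.
\item If $t\le3R^2$, then $t\,|\nabla S(x,t)|^2\le C\,Q(x,t)$.
\item If $t\le R^2$ and $1\le p\le n$, then
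$$\g_p(x,3t)\;P_t\big(1-\g_p(\cdot,t)\big)(x)\le C\,Q(x,3t).$$
\end{enumerate}
\end{prop}

\begin{proof}
(1). Let $\phi=\langle\nabla_x\log H,\xi\rangle$. Both $H$ and $\phi H$ solve the heat equation in $y$, so
$$\frac d{dt}\int_M\phi^2H\,dy=-2\int_M|\nabla\phi|^2H\,dy.$$
As $G(\xi,\xi)=\theta\int\phi^2H\,dy$ and $2/\theta'=e^{2Kt}$, it follows that
$$\p_tG(\xi,\xi)=-\frac{\theta'}{\theta}\,\Q(F_\xi)\le0.$$
This proves the monotonicity. Taking the trace and integrating in $t$ gives the integral bound, because $0\le\tr G\le n$.

For the other two parts, fix $T\le3R^2$ and write $Q=Q(x,T)$. Denote by $u^\xi_s$ and $e_\xi$ the functions associated with $F=F_\xi$. By \eqref{eprime} and \eqref{Qdef} there is an $s\in[T/3,2T/3]$, fixed from now on, such that
\begin{equation}\label{goods}
P_s(|\nabla^2u_s^\xi|^2)(x)\le CT^{-2}Q\,|\xi|^2\qquad\text{for all }\xi\in T_xM.
\end{equation}
Since $\theta(T)\le3\theta(s)$, formula \eqref{Qdef} also gives
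\begin{equation}\label{edrop}
0\le\theta(T)\big(e_\xi(T)-e_\xi(s)\big)\le3\Q(F_\xi).
\end{equation}

(2). Take $T=t$, and let $f=-\log H(x,\cdot,T)$ and $|\xi|=1$. Differentiating $S$ gives
$$\sqrt{\theta(T)}\,\langle\nabla S,\xi\rangle=\Cov_{x,T}(F_\xi,f)=\theta(T)e^{2KT}\int_M\langle\nabla F_\xi,\nabla f\rangle H\,dy-\Q(F_\xi,f),$$
where $\Q(\cdot,\cdot)$ is the bilinear form of $\Q$. Because $H\nabla f=-\nabla_yH$ and $\Delta$ commutes with the semigroup,
$$\int_M\langle\nabla F_\xi,\nabla f\rangle H\,dy=P_T(\Delta F_\xi)(x)=P_s(\Delta u^\xi_s)(x).$$
By \eqref{goods}, this is at most $C\sqrt Q/T$ in absolute value. Next, \eqref{LY} implies $\int|\nabla f|^2H\,dy\le C/T$, so $\Q(f)\le C$. The Cauchy--Schwarz inequality then gives $|\Q(F_\xi,f)|\le C\sqrt Q$, and (2) follows.

(3). Take $T=3t$, so that both $s$ and $b:=T-s$ lie in $[t,2t]$. Let $d\nu=H(x,z,s)\,dz$, and write $u^\xi=u^\xi_s=P_bF_\xi$. We may assume that $\g:=\g_p(x,T)>0$. Let $W\subset T_xM$ be spanned by the first $p$ eigenvectors of $G=G(x,T)$.

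We first show that $\xi\mapsto\nabla u^\xi(z)$ is nondegenerate on $W$ for most $z$. Put
$$A_\xi(z)=\big(\theta(T)e^{2Ks}\big)^{1/2}|\nabla u^\xi(z)|.$$
Then $\int A_\xi^2\,d\nu=\theta(T)e_\xi(s)$. By \eqref{Qdef} and \eqref{edrop}, this differs from $G(\xi,\xi)$ by at most $CQ|\xi|^2$. By \eqref{Poinc} and \eqref{goods}, $\Var_{x,s}A_\xi\le CQ|\xi|^2$. Since $(\alpha-\beta)^2\le|\alpha^2-\beta^2|$ for $\alpha,\beta\ge0$, we obtain
\begin{equation}\label{conc}
\int_M\Big(A_\xi-\sqrt{G(\xi,\xi)}\Big)^2d\nu\le CQ|\xi|^2.
\end{equation}
Choose a $G$-orthonormal basis $\zeta_1,\dots,\zeta_p$ of $W$. The vectors $\zeta_i$ and $(\zeta_i+\zeta_j)/\sqrt2$, $i\neq j$, satisfy $G(\xi,\xi)=1$ and $|\xi|^2\le1/\g$. By \eqref{conc} and Chebyshev's inequality, there is a set $Z$ with $\nu(Z)\le CQ/\g$ outside of which $|A_\xi^2-1|\le1/(4n)$ for all of these vectors. For $z\notin Z$, the matrix of the quadratic form $\xi\mapsto A_\xi(z)^2$ in the basis $(\zeta_i)$ therefore differs from the identity by at most $1/(2n)$ in each entry. Hence
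\begin{equation}\label{nondeg}
A_\xi(z)^2\ge\tfrac12G(\xi,\xi)\ge\tfrac12\g|\xi|^2\qquad\text{for }\xi\in W\text{ and }z\notin Z.
\end{equation}

Now consider, for each $z\in M$, the quadratic form on $T_xM$ given by
$$\mathcal D_z(\xi)=\Var_{z,b}F_\xi-\theta(b)|\nabla u^\xi(z)|^2.$$
It is nonnegative by \eqref{Poinc}. Using \eqref{eprime}, the identity $e^{-2Ks}\theta(b)=\theta(T)-\theta(s)$ and \eqref{edrop}, we get
$$\int_M\mathcal D_z(\xi)\,d\nu(z)=\int_s^T\theta'(r)\big(e_\xi(r)-e_\xi(s)\big)\,dr\le3\Q(F_\xi).$$
Thus $\int\tr\mathcal D_z\,d\nu\le3Q$.

Fix $z\notin Z$. Since $\dim W=p$, there is a unit vector $\xi\in W$ such that $\nabla u^\xi(z)$ is orthogonal to the first $p-1$ eigenvectors of $G(z,b)$. We apply \eqref{score} at $(z,b)$, with $F=F_\xi$ and the vector $\nabla u^\xi(z)$. The Cauchy--Schwarz inequality gives
$$\theta(b)|\nabla u^\xi(z)|^2\le\g_p(z,b)\Var_{z,b}F_\xi.$$
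Consequently, by \eqref{Poinc}, \eqref{nondeg} and part (1),
$$\tr\mathcal D_z\ge\big(1-\g_p(z,b)\big)\Var_{z,b}F_\xi\ge c\,\g\,\big(1-\g_p(z,t)\big).$$
Integrating over $M\setminus Z$ and adding the contribution of $Z$, we arrive at
$$\g\int_M\big(1-\g_p(z,t)\big)\,d\nu(z)\le CQ.$$
Finally, \eqref{LY} gives $\p_t\log H\ge-C/t$. Hence $H(x,z,t)\le CH(x,z,s)$, which proves (3).
\end{proof}

\section{A Volume Estimate and the Test Forms}\label{secTest}

For $x\in M$ and $1\le p\le n$, define
$$r_p(x)=\sup\left\{r\in(0,R]:\g_p(x,r^2)\ge\tfrac12\right\},$$
with $\sup\emptyset=0$. Then $R\ge r_1(x)\ge\dots\ge r_n(x)$. By Proposition \ref{propFisher}(1), for $0<r\le R$ we have $\g_p(x,r^2)\ge\frac12$ if and only if $r\le r_p(x)$.

\begin{prop}\label{propVol}
There is a measurable function $\rho:M\to[0,\infty]$ with $\int_M\rho\le CV$ such that, whenever $\rho(x)<\infty$,
$$\vol B(x,r)\le e^{\rho(x)}\prod_{p=1}^n\min\{r,r_p(x)\}\qquad\text{for all }0<r\le R.$$
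\end{prop}

\begin{proof}
We use a backward martingale, as in the decomposition of Lyons and Zheng \cite{LZ}. Let $(X_t)_{0\le t\le R^2}$ be the diffusion generated by $\Delta$, started from the normalized volume measure. The reversed process $Y_s=X_{R^2-s}$ has the same law. By It\^o's formula and \eqref{Seq},
$$\mathfrak m_s=S(Y_s,R^2-s)-S(Y_0,R^2)+\int_0^s\frac{\tr G(Y_\sigma,R^2-\sigma)}{\theta(R^2-\sigma)}\,d\sigma,\qquad0\le s<R^2,$$
is a martingale for the filtration of $Y$. Parts (1) and (2) of Proposition \ref{propFisher} give
$$\mathbb E\,\mathfrak m_s^2\le\frac2V\int_0^{R^2}\!\!\int_M|\nabla S|^2\,dx\,dt\le C.$$
By Doob's inequality, $\mathfrak m^*=\sup_s|\mathfrak m_s|$ satisfies $\mathbb E\,\mathfrak m^*\le C$. Let $\rho_1(x)$ be twice the expectation of $\mathfrak m^*$ when $X$ starts at $x$. Then $\int_M\rho_1\le CV$.

For $0<\e<r^2\le R^2$, every path satisfies
$$S(X_{r^2},r^2)\le S(X_\e,\e)+\int_\e^{r^2}\frac{\tr G(X_t,t)}{\theta(t)}\,dt+2\mathfrak m^*.$$
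We take expectations for the process started at $x$. Using \eqref{Svol}, \eqref{V1} and $1/\theta\le1/(2t)+K$, we obtain
\begin{equation}\label{step1}
\log\vol B(x,r)\le\frac n2\log\e+\sum_{p=1}^n\int_\e^{r^2}P_t\big(\g_p(\cdot,t)\big)(x)\,\frac{dt}{2t}+\rho_1(x)+C.
\end{equation}

Next, write $\g_p(t)=\g_p(\cdot,t)$ and put
$$\rho_2(x)=\sum_{p=1}^n\int_0^{R^2}\big(1-\g_p(x,t)\big)P_t\big(\g_p(t)\big)(x)\,\frac{dt}t.$$
By the symmetry of $P_t$ and Proposition \ref{propFisher}(3),
\begin{align*}
\int_M\big(1-\g_p(t)\big)P_t\big(\g_p(t)\big)&=\int_M\g_p(t)\,P_t\big(1-\g_p(t)\big)\\
&\le C\int_MQ(\cdot,3t)+\int_M\big(\g_p(t)-\g_p(3t)\big).
\end{align*}
Since $\int_0^{R^2}(\g_p(x,t)-\g_p(x,3t))\frac{dt}t\le\log3$, Proposition \ref{propFisher}(1) gives $\int_M\rho_2\le CV$.

In \eqref{step1} we bound $P_t(\g_p(t))(x)$ by $1$ when $t\le r_p(x)^2$. When $t>r_p(x)^2$ we have $1-\g_p(x,t)>\frac12$, so these times contribute at most $\rho_2(x)$ in total. Hence
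$$\log\vol B(x,r)\le\sum_{p=1}^n\log\max\big\{\sqrt\e,\min\{r,r_p(x)\}\big\}+\rho_1(x)+\rho_2(x)+C.$$
Let $\e\to0$ and take $\rho=\rho_1+\rho_2+C$.
\end{proof}

We now turn to the spectrum. Define
$$\mu_{k,p}=\inf_U\ \sup_{\omega\in U\setminus\{0\}}\frac{\int_M|\nabla\omega|^2}{\int_M|\omega|^2},$$
where $U$ runs over the $k$-dimensional spaces of smooth exact $p$-forms. These are the eigenvalues of the form $\int|\nabla\omega|^2$ on the $H^1$-closure of the exact forms. They are positive, because a parallel form is harmonic. Since $|d^*\omega|^2\le n|\nabla\omega|^2$, the min-max principle gives
\begin{equation}\label{lmu}
\l_{k,p}\le n\,\mu_{k,p}.
\end{equation}
The $k$-th eigenvalue of the rough Laplacian on $p$-forms is at most $\mu_{k,p}$. We will prove \eqref{eqA} and \eqref{eqB} with $\mu_{k,p}$ in place of $\l_{k,p}$, which covers both operators.

For fixed $t$ and $\y=(y_1,\dots,y_p)\in M^p$, our test form is the exact form
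$$\omega_\y=(4\theta(t))^{p/2}\,d\psi_{y_1}\wedge\dots\wedge d\psi_{y_p}.$$

\begin{lemma}\label{lemForms}
In either of the settings of Section \ref{secHeat}, we have for all $x,x'\in M$
\begin{gather}
\g_p(x,t)^p\le\int_{M^p}|\omega_\y(x)|^2\,d\y\le C,\label{f1}\\
\int_{M^p}|\nabla\omega_\y(x)|^2\,d\y\le Ct\int_M|\nabla^2\psi_y(x)|^2\,dy,\label{f2}\\
\int_{M^p}|\omega_\y(x)|\,|\omega_\y(x')|\,d\y\le Ce^{-d(x,x')^2/(120t)}.\label{f3}
\end{gather}
\end{lemma}

\begin{proof}
By definition, $4\theta\int d\psi_y\otimes d\psi_y\,dy=G$. Expanding in an eigenbasis of $G$ gives
$$\int_{M^p}|\omega_\y(x)|^2\,d\y=p!\sum_{i_1<\dots<i_p}\g_{i_1}\cdots\g_{i_p},$$
and \eqref{f1} follows from \eqref{Gle1}. The product rule and $4\theta\int|\nabla\psi_y|^2\,dy\le n$ give \eqref{f2}.

The left-hand side of \eqref{f3} is at most
$$\left(4\theta\int_M|\nabla\psi_y(x)|\,|\nabla\psi_y(x')|\,dy\right)^p.$$
Insert \eqref{psi}. Since $d(x,y)^2+d(x',y)^2\ge\frac12d(x,x')^2$, one half of the Gaussian exponent yields the factor $e^{-d(x,x')^2/(120t)}$. The remaining integral is bounded by the Cauchy--Schwarz inequality and \eqref{V2}.
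\end{proof}

\begin{prop}\label{propCount}
For $0<t\le R^2$ and $m>0$, the set
$$E=\left\{x\in M:\g_p(x,t)\ge\tfrac12,\ v(x,t)\le m\right\}$$
satisfies
$$\vol E\le C\left(km+\frac{V}{t\,\mu_{k,p}}\right)\qquad\text{for every }k\ge1.$$
\end{prop}

\begin{proof}
Norms and inner products of forms in this proof are those of $L^2(M)$. Bochner's formula gives
$$\int_M|\nabla^2\psi_y|^2\le\int_M\big((\Delta\psi_y)^2+K|\nabla\psi_y|^2\big).$$
Integrating in $y$ and using \eqref{psi}, \eqref{V2} and \eqref{f2}, we get
\begin{equation}\label{energy}
\int_{M^p}\|\nabla\omega_\y\|^2\,d\y\le CV/t.
\end{equation}
Let $\varphi_1,\dots,\varphi_{k-1}$ be orthonormal eigenforms for $\mu_{1,p},\dots,\mu_{k-1,p}$, and let $\Pi$ be the orthogonal projection onto their span. Every smooth exact form satisfies $\|\omega-\Pi\omega\|^2\le\mu_{k,p}^{-1}\|\nabla\omega\|^2$.

Put $I=\int\|1_E\,\omega_\y\|^2\,d\y$. By \eqref{f1}, $I\ge2^{-p}\vol E$. On the other hand,
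$$I=\sum_{j=1}^{k-1}\int_{M^p}\langle1_E\,\omega_\y,\varphi_j\rangle\langle\omega_\y,\varphi_j\rangle\,d\y+\int_{M^p}\langle1_E\,\omega_\y,\omega_\y-\Pi\omega_\y\rangle\,d\y.$$
By \eqref{energy}, the last integral is at most $\frac12I+CV/(t\mu_{k,p})$. By \eqref{f3}, the $j$-th term of the sum is at most
$$C\int_E\int_Me^{-d(x,x')^2/(120t)}\big(|\varphi_j(x)|^2+|\varphi_j(x')|^2\big)\,dx'\,dx.$$
For $x\in E$, the integral of the exponential in $x'$ is at most $Cv(x,t)\le Cm$. For any $x'$, its integral over $x\in E$ is at most
$$m\int_M\frac{e^{-d(x,x')^2/(120t)}}{v(x,t)}\,dx\le Cm.$$
Both bounds come from \eqref{V2}. Each term of the sum is therefore at most $Cm$, and the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{ThmA}}\label{secA}

We apply Propositions \ref{propVol} and \ref{propCount} at one well-chosen point. Let $C_0$ be the constant in Proposition \ref{propCount}, and put
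$$A=\max\{4,8nC_0\},\qquad m=\frac{V}{A(k+N)},\qquad t_p=\frac{A}{\mu_{k,p}}.$$
We discard the following sets.
\begin{enumerate}
\item The set where $\rho>C_1$. For a suitable $C_1=C_1(n)$, its volume is at most $V/4$.
\item The set where $\vol B(x,R)<m$. Its volume is at most $mN\le V/4$.
\item For each $p$ with $t_p<R^2$, the set $E$ of Proposition \ref{propCount} with $t=t_p$. Its volume is at most $2C_0V/A\le V/(4n)$.
\end{enumerate}
Their total volume is at most $3V/4$, so some point $x$ remains. By continuity there is an $r\in(0,R]$ with $\vol B(x,r)=m$. Let $\ell_p=\min\{r,r_p(x)\}$. Then $R\ge\ell_1\ge\dots\ge\ell_n$, and Proposition \ref{propVol} gives
\begin{equation}\label{prodl}
\ell_1\cdots\ell_n\ge e^{-C_1}m.
\end{equation}

We claim that $\ell_p^2\le t_p$ for every $p$. This is clear if $t_p\ge R^2$. Otherwise $x$ lies outside the corresponding set in (3), which leaves two possibilities. If $\g_p(x,t_p)<\frac12$, then $r_p(x)^2\le t_p$. If $v(x,t_p)>m$, then $r^2<t_p$. The claim follows.

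Thus $\mu_{k,j}\le A\ell_j^{-2}\le A\ell_p^{-2}$ for $j\le p$, and
$$R^{-2}+\max_{j\le p}\mu_{k,j}\le(1+A)\,\ell_p^{-2}.$$
Multiplying over $p$ and using \eqref{prodl} and \eqref{lmu} proves \eqref{eqA}. When $K=0$ we have $k+N\le2k$, which gives \eqref{eqA0}. \qed

\section{Proof of Theorem \ref{ThmB}}\label{secB}

Let $C_1$ be as in Section \ref{secA}, and let $E_0=\{\rho\le C_1\}$, so that $\vol E_0\ge3V/4$. For $x\in E_0$, Proposition \ref{propVol} with $r=R$ gives
$$v_0\le e^{C_1}r_1(x)\cdots r_n(x)\le e^{C_1}R^{p-1}r_p(x)^{n-p+1}.$$
Hence $R\ge r_p(x)\ge w$ on $E_0$, where
$$w=\left(\frac{e^{-C_1}v_0}{R^{p-1}}\right)^{1/(n-p+1)}.$$
For every $t\le w^2$ we therefore have $\g_p(\cdot,t)\ge\frac12$ on $E_0$. Also $v(\cdot,t)\le Ct^{n/2}$ by \eqref{V1}. Proposition \ref{propCount} now yields
$$\frac34V\le C_2\left(kt^{n/2}+\frac{V}{t\,\mu_{k,p}}\right)$$
with $C_2=C_2(n)$. Choose
$$t=\min\left\{w^2,\left(\frac{V}{4C_2k}\right)^{2/n}\right\}.$$
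Then $\mu_{k,p}\le2C_2/t$, and \eqref{eqB} follows from \eqref{lmu}. The statement for orientable manifolds follows from $\l_{k,p}=\l_{k,n+1-p}$. Optimality is proved in Section \ref{secModels}. \qed

\section{Proof of Theorem \ref{ThmC}}\label{secC}

Here $K=0$ and $\theta(t)=2t$. The estimates of Section \ref{secHeat} hold for all $t>0$, whether or not $M$ is compact. If $r^2\le2/\l$, the assertion follows from Bishop's inequality. So let $T=r^2>2/\l$.

Put $\eta=e^{-d(o,\cdot)/r}$. Then $|\nabla\eta|\le\eta/r$, and $\int\eta^2\le Cv(o,T)$ by the Bishop--Gromov theorem. For $\delta>0$, the function $\zeta=(\eta-\delta)_+$ is Lipschitz and compactly supported.

Fix $t\le T/2$. Since $\Ric\ge0$, every smooth function $\psi$ satisfies
$$|\nabla^2\psi|^2\le(\Delta\psi)^2+\operatorname{div}\big(\nabla^2\psi(\nabla\psi)-\Delta\psi\,\nabla\psi\big).$$
Multiplying by $\zeta^2$, integrating by parts and absorbing the Hessian term gives
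$$\int_M\zeta^2|\nabla^2\psi|^2\le C\int_M\big(\zeta^2(\Delta\psi)^2+|\nabla\zeta|^2|\nabla\psi|^2\big).$$
We apply this to $\psi=\psi_y$ and integrate in $y$. By \eqref{psi}, \eqref{V2} and \eqref{f2},
$$\int_{M^p}\int_M\zeta^2|\nabla\omega_\y|^2\,dx\,d\y\le\frac Ct\,v(o,T).$$
The spectral gap, applied to the form $\zeta\omega_\y$, gives
$$\l\int_M\zeta^2|\omega_\y|^2\le C\int_M\big(\zeta^2|\nabla\omega_\y|^2+|\nabla\zeta|^2|\omega_\y|^2\big).$$
Integrate in $\y$, use \eqref{f1}, and let $\delta\to0$. The result is
$$\int_M\eta^2\,\g_p(\cdot,t)^p\le\frac{C\,v(o,T)}{\l t}.$$
By \eqref{Gauss}, $H(o,\cdot,T-t)\le C\eta^2/v(o,T)$. Jensen's inequality therefore gives $P_{T-t}(\g_p(\cdot,t))(o)\le C(\l t)^{-1/p}$. Since $\tr G\le p-1+n\g_p$, we conclude that
\begin{equation}\label{trace}
P_{T-t}(\tr G_t)(o)\le p-1+C(\l t)^{-1/p}\qquad\text{for }t\le T/2.
\end{equation}

On a noncompact manifold, \eqref{Seq} holds weakly, because \eqref{Gauss} and \eqref{LY} justify the integration in $y$. On the time interval $[1/\l,T]$, its right-hand side is bounded, and $|S|$ grows at most linearly in space by \eqref{V1} and \eqref{Svol}. Solutions of the heat equation with such growth are unique when $\Ric\geq 0$ (see \cite[Chapter 11]{Grigoryan}). Hence Duhamel's formula applies:
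$$S(o,T)=P_{T-1/\l}S_{1/\l}(o)+\int_{1/\l}^TP_{T-t}(\tr G_t)(o)\,\frac{dt}{2t}.$$
We have $S_{1/\l}\le-\frac n2\log\l+C$ everywhere. Using \eqref{trace} on $[1/\l,T/2]$ and $\tr G\le n$ on $[T/2,T]$, we find
$$S(o,T)\le-\frac n2\log\l+\frac{p-1}2\log(\l T)+C.$$
In view of \eqref{Svol}, this is the desired estimate. \qed

\section{Sharpness and Model Spaces}\label{secModels}

Let $1\le p\le(n+1)/2$ and $q=n-p+1$, so that $q\ge\max\{p,2\}$. For $0<\e\le L$, consider
$$M=\big(\R^{p-1}/L\mathbb Z^{p-1}\big)\times S^q_\e,$$
where $S^q_\e$ is the round sphere of radius $\e$. If $p=1$ we take $L=\e$. This manifold is orientable and has nonnegative sectional curvature. We write $\asymp$ for equality up to factors depending on $n$. Then $D\asymp L$ and $V\asymp L^{p-1}\e^q$. For $p\ge2$, the ratio $V/D^n\asymp(\e/L)^q$ thus realizes every degree of collapse.

By separation of variables, the number of Hodge eigenvalues not exceeding $\l$, counted over all degrees, is at most
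\begin{equation}\label{countmodel}
C\,(1+L^2\l)^{(p-1)/2}(1+\e^2\l)^{q/2}.
\end{equation}
All positive eigenvalues are at least $cL^{-2}$.

We claim that $\l_{1,p}\ge c\e^{-2}$. An exact eigenform of degree $p$ is the differential of an eigenform $\beta$ of degree $p-1$ with the same eigenvalue. Suppose this eigenvalue is smaller than the least positive Hodge eigenvalue of $S^q_\e$. Then $\beta$ is a sum of products whose spherical factors are harmonic, and hence of degree $0$ or $q$. As $p-1<q$, the form $\beta$ is pulled back from the torus, where it has top degree. So $d\beta=0$, which is a contradiction.

Taking $\l=\l_{k,p}\ge c\e^{-2}$ in \eqref{countmodel} gives $k\le CV\l_{k,p}^{n/2}$. Therefore
$$\l_{k,p}\ge c\left[\left(\frac kV\right)^{2/n}+\left(\frac{D^{p-1}}{V}\right)^{2/(n-p+1)}\right]\qquad\text{for all }k\geq 1.$$
This proves the optimality stated in Theorem \ref{ThmB}. For $p\ge2$ it also shows that $\l_{1,p}V^{2/n}\to\infty$ as $\e/L\to0$. By duality, the same is true in all degrees between $2$ and $n-1$.

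Next, take $\l=\l_k$ in \eqref{countmodel}. We have $\Lambda_{k,j}\ge\l_k$ for all $j$, and $\Lambda_{k,j}\ge c(\e^{-2}+\l_k)$ for $j\ge p$. Hence
$$\left(\frac kV\right)^2\le C\,\l_k^{p-1}\big(\e^{-2}+\l_k\big)^q\le C\,\Lambda_{k,1}\cdots\Lambda_{k,n}.$$
So the second inequality in \eqref{eqA0} is an equality up to a dimensional factor on each of these manifolds, for all $k$ simultaneously.

Finally, let $p\le n/2$ and $M=\R^{p-1}\times S^q_\e$. Every component of a $p$-form has spherical degree between $1$ and $q-1$, so the spectrum on $p$-forms lies in $[c\e^{-2},\infty)$. Since $\vol B(o,r)\asymp\e^qr^{p-1}$ for $r\ge\e$, neither exponent in Theorem \ref{ThmC} can be improved.

\end{document}
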